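\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ques}[thm]{Question}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Alt}{\mathrm{Alt}}

\begin{document}

\title{Growth of periodic simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely generated simple torsion groups of intermediate growth and compute their growth functions up to equivalence. Let $\alpha_0\approx0.7674$ be the volume exponent of the first Grigorchuk group. For every $\alpha\in(\alpha_0,1)$ we obtain a simple group of growth $\exp(R^\alpha)$, and we realize every function that varies regularly between two such rates. We also embed the first Grigorchuk group in a simple torsion group of volume exponent $\alpha_0$.
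\end{abstract}

\maketitle

\section{Introduction}

For a group $\Gamma$ with a finite symmetric generating set, write $|g|$ for word length and
\[
v_\Gamma(R)=\#\{g\in\Gamma:\ |g|\le R\}
\]
for the growth function. We write $v_1\simeq v_2$ if $v_1(R)\le v_2(CR)$ and $v_2(R)\le v_1(CR)$ for some $C$ and all large $R$. The class of $v_\Gamma$ is independent of the generating set. Growth that is neither polynomial nor exponential is called intermediate. The limit of $\log\log v_\Gamma(R)/\log R$, when it exists, is the \emph{volume exponent} of $\Gamma$.

Groups of intermediate growth were discovered by Grigorchuk \cite{Gri84}. The first intermediate growth functions to be computed were those of permutational wreath products, in the work of Bartholdi and Erschler \cite{BE1}. Let $\lambda_0$ be the positive root of $X^3-X^2-2X-4$ and put
\[
\alpha_0=\log2/\log\lambda_0\approx0.7674 .
\]
They went on to prove that any function with $f(2R)\le f(R)^2\le f(\lambda_0R)$ for large $R$ is equivalent to the growth function of a group \cite{BE2}. Their lower estimates rely on a normal subgroup of lamps. Erschler and Zheng \cite{EZ} showed how to obtain lower estimates in groups that have no lamps. They proved that the first Grigorchuk group has volume exponent $\alpha_0$, matching the upper bound of \cite{Bar98,MP}.

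Much less is known for simple groups. Grigorchuk's question whether a finitely generated simple group can have intermediate growth was answered positively by Nekrashevych \cite{Nek18}, using topological full groups. Nekrashevych later embedded the first Grigorchuk group in such a group, and showed that simple groups have a continuum of growth types \cite{Nek25}. Bartholdi, Nekrashevych and Zheng \cite{BNZ} proved upper bounds $\exp(R^\alpha)$ with $\alpha<1$ for the groups of \cite{Nek18} and for the simple overgroup of the Grigorchuk group. Related constructions give simple torsion groups of exponential growth \cite{Zhang}. To our knowledge, it has remained open to determine the growth of any simple group of intermediate growth, or even its volume exponent. We settle this problem.

\begin{theorem}\label{A}
For every $\alpha\in(\alpha_0,1)$ there is a finitely generated simple torsion group $\Gamma$ with $v_\Gamma(R)\simeq\exp(R^\alpha)$.
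\end{theorem}

Theorem \ref{A} is a special case of the following counterpart, for simple groups, of the realization theorem of \cite{BE2}.

\begin{theorem}\label{B}
Let $\alpha_0<\beta\le\gamma<1$ and $K\ge1$. Suppose that $\phi:[1,\infty)\to(0,\infty)$ satisfies
\begin{equation}\label{eq:reg}
K^{-1}(R/r)^\beta\le\phi(R)/\phi(r)\le K(R/r)^\gamma\qquad\text{for all }R\ge r\ge1 .
\end{equation}
Then there are a finitely generated simple torsion group $\Gamma$ and a constant $C$ such that
\[
C^{-1}\phi(R)\le\log v_\Gamma(R)\le C\phi(R)\qquad\text{for all }R\ge1.
\]
In particular $v_\Gamma\simeq\exp\phi$.
\end{theorem}

For example, $\phi$ can be $R^\alpha\log^\kappa(R+2)$ with $\alpha\in(\alpha_0,1)$ and any real $\kappa$. Taking $\phi$ to be piecewise a power, we get a simple group for which $\log\log v_\Gamma(R)/\log R$ has lower limit $\beta$ and upper limit $\gamma$.

By the theorem of Erschler and Zheng, a finitely generated group containing the first Grigorchuk group cannot have volume exponent below $\alpha_0$. This bound is attained by a simple group.

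\begin{theorem}\label{C}
The first Grigorchuk group is a subgroup of a finitely generated simple torsion group $\Gamma$ with
\[
\log v_\Gamma(R)=R^{\alpha_0}(\log R)^{1+o(1)} .
\]
\end{theorem}

All three statements are deduced from Theorem \ref{main}, which computes the growth of an explicit family of groups.

\subsection{Sketch of the arguments}

A Grigorchuk group $G_\omega$ acts on the half-line $\N$. We take six copies of $\N$, which we call lanes. The group $\Gamma$ is generated by $G_\omega$ acting in two lanes, by even permutations of the lanes, and by even permutations of the lanes over a set $P\subset\N$ of marked vertices. The set $P$ is periodic up to rare defects, which are periodic up to much rarer defects, and so on. This makes $\Gamma$ simple. The mechanism is that of \cite{Matui,Nek19,Nek25}, and the use of widely separated scales is in the spirit of \cite{KP}.

We prove that $\log v_\Gamma(L_n)$ is comparable to $n2^n$, where $L_n$ is an explicit number. Informally, $L_n$ is the cost of moving every point across an interval of length $2^n$.

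The lower estimate uses two notions from \cite{EZ}. There, substitutions produce a \emph{cube independent} sequence $g_n$, whose terms act on all subtrees of a level at once and whose subproducts form \emph{quasi-cubic sets}. The elements $g_n$ are then modified with the help of rigid stabilizers, so that one controls where their effect takes place. Our argument has two analogous steps. A quasi-cubic set spreads a short operation over $2^{n-1}$ places, at total cost $O(L_n)$. This operation is repeated at every mark of the current scale, so its translates overlap. A commutator with a permutation of lanes confines it to the defects of the next scale, and then it can be spread again. In \cite{EZ} the conclusion is reached through a random walk with non-trivial Poisson boundary. Here the extra lanes let us count elements directly, and nothing is lost in the exponent.

For the upper estimate we count crossings of intervals, as in \cite{BNZ}, with the weights of \cite{Bar98,BE2}. Each generation of defects breaks the symmetry behind the contraction inequality. Losing an unknown constant at each generation would leave the growth undetermined. We therefore place the defects so that the loss is known exactly. At two consecutive levels, called neutral, the upper estimate claims no contraction at all. The marks sit next to the edges of these levels, and this lets the elements $g_n$ pass those edges at negligible cost.

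\subsection{Organization of the paper}

Section \ref{sec:prelim} describes Grigorchuk groups and the weights. Section \ref{sec:main} defines the groups $\Gamma$ and proves that they are simple. Section \ref{sec:cube} constructs the cube independent elements. The lower and upper volume estimates are proved in Sections \ref{sec:lower} and \ref{sec:upper}, and Theorems \ref{A}--\ref{C} in Section \ref{sec:appl}. Section \ref{sec:final} lists what is left open.

\medskip
\emph{Conventions:}
\begin{itemize}
\item Groups act on the right, $[g,h]=g^{-1}h^{-1}gh$, and $\N=\{0,1,2,\dots\}$.
\item $C$ and $c_0$ denote positive constants that may change from line to line. They may depend on the parameters of the group, but not on a level or a word.
\item $f_1\asymp f_2$ means that $f_1/f_2$ is bounded above and below by positive constants.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Grigorchuk groups acting on the half-line}

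Regard $\N$ as a path. The \emph{level} of the edge $\{y-1,y\}$ is the exponent of $2$ in $y$. Let $a$ be the involution exchanging the endpoints of every edge of level $0$.

Edges of positive level are pairwise disjoint. A \emph{switch} is a permutation of $\N$ that exchanges the endpoints of all edges whose level lies in a given set of positive integers, and fixes the other vertices. It is \emph{open} at the levels in this set and \emph{closed} at the others. Switches form an abelian group of exponent $2$.

Let $\omega=\omega_1\omega_2\ldots$ be a sequence in $\{b,c,d\}$ in which all three letters occur. Identify $x\in\{b,c,d\}$ with the switch that is closed at level $n$ exactly when $\omega_n=x$. Then $B=\{1,b,c,d\}$ is a Klein four-group. The group $G_\omega=\langle a,b,c,d\rangle$ is the Grigorchuk group of \cite{Gri84}, in its action on the orbit of $1^\infty$. The first Grigorchuk group corresponds to $\omega=(dcb)^\infty$; see \cite[Section 3]{Nek25} for this description.

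For $n\ge1$, an \emph{$n$-tile} is an interval $\{i2^n,\dots,(i+1)2^n-1\}$. The first one is denoted by $I_n$. Let $\partial_n$ be the set of ends of $n$-tiles. Let $\iota_n$ be the permutation that reflects every $n$-tile. It complements the last $n$ binary digits, so these reflections commute with each other. A switch preserves $\partial_n$, and its action on $\partial_n$ involves only the levels $\ge n$.

For $y\in\N$ fix a product $u_y$ of $y$ generators of $G_\omega$ whose $i$-th factor exchanges $i-1$ and $i$. The levels of the edges in a tile read the same from either end. Hence, for $e\in\partial_n$ and $y<2^n$, the vertex $eu_y$ lies in the $n$-tile of $e$, at distance $y$ from $e$.

\subsection{Weights}

\begin{notation}\label{param}
The parameters of our groups are:
\begin{itemize}
\item a sequence $\omega$ in which each of $b,c,d$ occurs with bounded gaps;
\item integers $-1=j_0<j_1<j_2<\cdots$ with $j_{k+1}\ge j_k+5$ and $j_{k+1}/j_k\to\infty$.
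\end{itemize}
The levels $j_k$ and $j_k+1$, for $k\ge1$, are \emph{neutral}. The other levels $n\ge1$ are \emph{regular}.

Define $p_n:B\to[0,\infty)$ by $p_n(1)=0$ and the following recursion, where
\[
s_n=p_n(b)+p_n(c)+p_n(d).
\]
Start with $p_1(b)=p_1(c)=p_1(d)=1$. If $n$ is regular, put $p_{n+1}(\omega_n)=s_n/2$ and leave the other two values unchanged. If $n$ is neutral, put $p_{n+1}=p_n$. Finally, set
\[
L_n=2^ns_n .
\]
\end{notation}

At regular levels this is the recursion of \cite{BE2}, up to normalization.

\begin{lem}\label{weights}
\begin{enumerate}
\item[(i)] Each $p_n$ is subadditive on $B$. Moreover $p_n\le p_{n+1}$ and $s_{n+1}\le\frac32s_n$.
\item[(ii)] There are $c_0>0$ and $\delta\in(0,\frac12]$ such that $p_n(x)\ge c_0s_n$ for $x\ne1$, and $s_n\ge c_02^{\delta(n-m)}s_m$ for $m\le n$.
\item[(iii)] Suppose that the levels $n,\dots,n+t-1$ are regular and that $\omega$ runs cyclically through the three letters on them. Then $s_{n+t}\asymp(\lambda_0/2)^ts_n$, with absolute constants.
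\end{enumerate}
\end{lem}

\begin{proof}
(i) Subadditivity means that the three weights satisfy the triangle inequalities. These say that $p_n(x)\le s_n/2\le p_n(y)+p_n(z)$ whenever $\{x,y,z\}=\{b,c,d\}$. Replacing $p_n(x)$ by $s_n/2$ therefore does not decrease it, and preserves the triangle inequalities. It adds at most $s_n/2$ to the sum.

(ii) Since $j_{k+1}-j_k\to\infty$, there is $D$ such that every letter occurs at a regular level among any $D$ consecutive levels. So $p_{n+D}(x)\ge s_n/2$ for all $x\neq1$, and $s_{n+D}\ge\frac32s_n$. Both claims follow from this and (i).

(iii) For $n\le m\le n+t-3$ the three weights at level $m+3$ are $s_m/2$, $s_{m+1}/2$ and $s_{m+2}/2$. Thus $2s_{m+3}=s_m+s_{m+1}+s_{m+2}$. The sequence $(\lambda_0/2)^m$ satisfies the same recurrence. Its coefficients are positive, and $s_n\le s_{n+1}\le s_{n+2}\le\frac94s_n$, so the two sequences can be compared by induction.
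\end{proof}

\section{Main construction}\label{sec:main}

\subsection{The marked vertices}

Let $k\ge1$. A $(j_k+2)$-tile contains eight points of $\partial_{j_k}$. Number them $1,\dots,8$ from left to right. The pairs $\{2,3\}$, $\{4,5\}$, $\{6,7\}$ are its edges of levels $j_k$ and $j_k+1$. Let $M_k\subset\N$ be the set of all points numbered $3,4,5$ or $6$, and define
\[
P_k=M_k\ \cup\ M_{k+1}\iota_{j_k}\ \cup\ M_{k+2}\iota_{j_{k+1}}\iota_{j_k}\ \cup\ \cdots\ \subset\ \partial_{j_k}.
\]
The set $P_{k+1}\subset\partial_{j_{k+1}}$ consists of points numbered $1$ or $8$. So $P_{k+1}\iota_{j_k}$ consists of points numbered $2$ or $7$, and
\begin{equation}\label{eq:P}
P_k=M_k\sqcup P_{k+1}\iota_{j_k},\qquad P_k\iota_{j_k}=M_k\sqcup P_{k+1}.
\end{equation}
The \emph{marked} vertices are the elements of $P=P_1$.

Suppose that $k\ge0$ and $j_k+2\le n\le j_{k+1}$. Let $Z_k$ be the union of the first $k$ terms in the definition of $P_1$. It is invariant under $\iota_n$ and has period $2^n$. For an $n$-tile $T$ we have
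\begin{equation}\label{eq:marks}
P\cap T=(Z_k\cap T)\ \cup\ (P_{k+1}\cap T)\,\iota_{j_k}\cdots\iota_{j_1},
\end{equation}
and $P_{k+1}\cap T$ consists of ends of $T$. We call $T$ \emph{standard} if $P_{k+1}\cap T$ is empty.

\begin{fact}\label{tiles}
\begin{enumerate}
\item[(i)] If $j_k+2\le n\le j_{k+1}$, then $I_n$ is standard and its marks are symmetric. Every standard $n$-tile is a translate of $I_n$, marks included.
\item[(ii)] For each $n$ there are at most $16$ marked $n$-tiles up to translation.
\item[(iii)] If $m,m+1,m+2$ are regular, then every $(m+3)$-tile contains a standard $(m+1)$-tile. Among any five consecutive positive integers there is such an $m$.
\end{enumerate}
\end{fact}

\begin{proof}
By \eqref{eq:P}, the vertex $0$ lies in no $P_i$. Hence $2^{j_{k+1}}-1\notin P_{k+1}$ as well, and (i) follows from \eqref{eq:marks}. The same formula gives at most four types of $n$-tiles, except when $n=j_k+1$ with $k\geq1$. In that case a tile consists of two $j_k$-tiles. This proves (ii).

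In (iii) we have $j_k+2\le m$ and $m+3\le j_{k+1}$ for some $k$. A middle quarter of an $(m+3)$-tile avoids $\partial_{m+3}\supset P_{k+1}$, so it is standard. The excluded values of $m$ form the intervals $[j_k-2,j_k+1]$, and no two of these are adjacent.
\end{proof}

\subsection{The group}

Let $\Omega=\N\times\{1,\dots,6\}$. The point $(y,l)$ lies \emph{over} $y$, in \emph{lane} $l$. For a permutation $h$ of $\N$, let $h^{(lm)}$ act as $h$ in the lanes $l$ and $m$, and trivially in the other lanes. Let $\bar h$ act as $h$ in all six lanes. For $A\subset\N$ and $\sigma\in\Alt(6)$, let $\sigma_A$ permute the lanes by $\sigma$ over every vertex of $A$, and fix all other points.

We define $\Gamma\le\mathrm{Sym}(\Omega)$ to be the group generated by the finite symmetric set
\[
S=\{a^{(12)},b^{(12)},c^{(12)},d^{(12)}\}\cup\{\sigma_\N,\ \sigma_P:\ \sigma\in\Alt(6)\}.
\]
It contains a copy of $G_\omega$. Our main result is the following.

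\begin{thm}\label{main}
For all parameters as in Notation \ref{param}, the group $\Gamma$ is a simple torsion group, and
\[
\log v_\Gamma(L_n)\asymp n2^n .
\]
\end{thm}

Let $H$ be the group of permutations $h$ of $\N$ with $h^{(12)}\in\Gamma$, and put $\|h\|=|h^{(12)}|$. Conjugating by elements $\sigma_\N$ shows that $|h^{(lm)}|\le\|h\|+2$ and $|\bar h|\le3\|h\|+4$. For $A\subset\N$ put
\[
\ell(A)=\max_{\sigma\in\Alt(6)}|\sigma_A|,
\]
with $\ell(A)=\infty$ if some $\sigma_A$ is not in $\Gamma$. We have the identities
\begin{equation}\label{eq:bool}
\begin{gathered}
\bar h^{-1}\sigma_A\bar h=\sigma_{Ah},\qquad [\sigma_A,\tau_{A'}]=[\sigma,\tau]_{A\cap A'},\\
\sigma_{A\setminus A'}=\sigma_A\,\sigma_{A\cap A'}^{-1},\qquad \sigma_{A\cup A'}=\sigma_{A\setminus A'}\,\sigma_{A'} .
\end{gathered}
\end{equation}
Computing intersections by commutators in a perfect group is a well-known device, see \cite{Barr,Matui}. As $\Alt(6)$ is perfect, the identities give
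\begin{equation}\label{eq:cost}
\ell(Ah)\le\ell(A)+6\|h\|+8,\qquad \ell(A\setminus A'),\ \ell(A\cup A')\le C\big(\ell(A)+\ell(A')\big).
\end{equation}
Next, let $x$ be an involution of $\N$ and let $A$ be $x$-invariant. Let $x|_A$ agree with $x$ on $A$ and be trivial elsewhere. Checking each lane in turn gives
\begin{equation}\label{eq:restrict}
[x^{(13)},\sigma_A]=(x|_A)^{(12)}\qquad\text{for }\sigma=(1\,2)(5\,6).
\end{equation}

For $k\ge1$, let $Q_k$ be the set of endpoints of the edges of levels $j_k$ and $j_k+1$. Let $\Theta_k$ be the group of switches $\{x|_{Q_k}:x\in B\}$. Fix a letter $y_k\in\{b,c,d\}$ that is open at both of these levels.

\begin{lem}\label{cheap}
For $k\ge1$ we have $\ell(P_k)\le C4^{j_{k-1}}$. Moreover $\Theta_k\le H$, and $\|\tau\|\le C4^{j_{k-1}}$ for $\tau\in\Theta_k$.
\end{lem}

\begin{proof}
By \eqref{eq:P} we have $P_{k+1}=P_k\iota_{j_k}\setminus P_k$. On $\partial_{j_k}$ the reflection $\iota_{j_k}$ agrees with $u_{2^{j_k}-1}$. So \eqref{eq:cost} gives $\ell(P_{k+1})\le C_1(\ell(P_k)+2^{j_k})$ for a constant $C_1\ge1$. Since $\ell(P_1)=1$, induction yields $\ell(P_{k+1})\le(2C_1)^k2^{j_k}$. This is at most $C4^{j_k}$, because $j_k/k\to\infty$.

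The set $Q_k$ consists of the points numbered $2,\dots,7$, so $Q_k=P_k\cup P_ky_k$. Now apply \eqref{eq:cost} and \eqref{eq:restrict}.
\end{proof}

\subsection{Folding and simplicity}

Let $w=w_1\cdots w_R$ be a word in $S$. The \emph{trajectory} of a point $z$ is the sequence $z,zw_1,zw_1w_2,\dots,zw$. Each step changes the underlying vertex by at most $1$.

We also let the generators act on the finite set $I_n\times\{1,\dots,6\}$. The rules are the same as in $\Omega$, except that $b,c,d$ now fix the right end of $I_n$. We call this the \emph{closed tile} $I_n$.

Suppose that $n$ is regular. By Fact \ref{tiles}(i), the reflection $\iota_n$ commutes with the action of the generators on the closed tile $I_n$. For the same reason the \emph{folding map} $I_{n+1}\to I_n$, which identifies $y$ with $y\iota_{n+1}$, commutes with their actions on the two closed tiles.

\begin{prop}\label{simple}
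The group $\Gamma$ is simple.
\end{prop}

\begin{proof}
Let $N$ be a normal subgroup containing an element $g\neq1$, represented by a word $w$. Let $z$ be a point moved by $g$. Take $m$ large, with $m,m+1,m+2$ regular. Then $w$ moves $z$ in the closed tile $I_m$, so it also moves the mirror image $z'$ of $z$ in that tile. By folding, $w$ moves $z'$ in the closed tile $I_{m+1}$. As $m$ is large, $z'$ is at distance more than $|w|$ from both ends of $I_{m+1}$. Hence $g$ moves the corresponding point over every standard $(m+1)$-tile.

Take $k$ with $j_k-1\ge m+3$. For $e\in P_k$ let $W_e$ be the $(j_k-1)$-tile containing $e$. Then $P_k\cap W_e=\{e\}$. By \eqref{eq:marks}, the coordinates $y\mapsto eu_y$, $0\le y<2^{j_k-1}$, identify all the $W_e$ with each other, respecting levels and marks. Let $\Lambda$ be the group of permutations that act over every $W_e$ by the same even permutation in these coordinates, and trivially elsewhere. It is a finite simple group.

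We claim that $\Lambda\le\Gamma$. By Lemma \ref{cheap}, $\Gamma$ contains all $\sigma_{P_ku_y}$. It also contains the conjugates of $(1\,3\,5)_{P_k}$ by the elements $u_y^{(34)}$. In our coordinates these are the $3$-cycles $\big((0,1)\ (y,3)\ (0,5)\big)$. A finite transitive permutation group generated by $3$-cycles is the full alternating group, and the claim follows.

By Fact \ref{tiles}(iii), $g$ moves a point $z''$ that lies over some $eu_y\in W_e$ at distance more than $|w|$ from the ends of $W_e$. Choose a $3$-cycle $\sigma$ such that $\pi=\sigma_{P_ku_y}$ moves $z''$ and fixes $z''g$. The element $g$ acts on the support of $\pi$ in the same way over all the $W_e$. So $g^{-1}\pi g\in\Lambda$. This element moves $z''g$, and therefore differs from $\pi$. Thus $1\ne[\pi,g]\in N\cap\Lambda$, and $\Lambda\le N$.

Consider the family of sets $A$ such that $\sigma_A\in N$ for all $\sigma$. It contains $P_k$. By \eqref{eq:bool} it is closed under finite unions and under translation by $G_\omega$. The set $P_k$ meets every $(j_k+2)$-tile, so finitely many of its translates cover $\N$. Hence all $\sigma_\N$ lie in $N$. Now \eqref{eq:bool} shows that all $\sigma_P$ lie in $N$, and \eqref{eq:restrict} with $A=\N$ shows that the remaining generators do. So $N=\Gamma$.
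\end{proof}

\section{Cube independent elements}\label{sec:cube}

\subsection{Moving blocks in parallel}

For $e\in\partial_n$, the \emph{block} $[e]_n$ is the set of vertices in the $n$-tile of $e$ that have the same parity as $e$. The blocks of level $n$ partition $\N$, and $[e]_1=\{e\}$. For $A\subset\partial_n$, let $[A]_n$ be the union of the blocks $[e]_n$, $e\in A$.

We say that $h\in H$ \emph{induces} $\xi$ at level $n$ if $[e]_nh=[e\xi]_n$ for all $e\in\partial_n$. For example, $a$ induces $\iota_n$ at level $n$, for every $n$.

For $e\in\partial_{n+1}$, list the points of $\partial_n$ in its $(n+1)$-tile as $e=e_1,e_2,e_3,e_4$, in order of distance from $e$. Then $\{e_2,e_3\}$ is an edge of level $n$, and
\begin{equation}\label{eq:block}
[e]_{n+1}=[e_1]_n\sqcup[e_3]_n .
\end{equation}
The next lemma is a form of the substitutions used in \cite{BE2,EZ}, stated for arbitrary switches.

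\begin{lem}\label{double}
Suppose that $h$ induces a switch $\xi$ at level $n$.
\begin{enumerate}
\item[(i)] If $\xi$ is open at level $n$, then $hah$ induces $\xi$ at level $n+1$.
\item[(ii)] Suppose that $\xi$ is closed and $\eta$ is open at level $n$. If $h'$ and $h''$ induce $\eta$ and $\eta\xi$ at level $n$, then $h'ahah''$ induces $\xi$ at level $n+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e\in\partial_{n+1}$ and $f=e\xi$. In case (i), applying $\xi,\iota_n,\xi$ in turn gives
\[
e_1\mapsto f_1\mapsto f_2\mapsto f_3,\qquad e_3\mapsto e_2\mapsto e_1\mapsto f_1 .
\]
In case (ii) put $f'=e\eta$. Applying $\eta,\iota_n,\xi,\iota_n,\eta\xi$ gives
\[
e_1\mapsto f'_1\mapsto f'_2\mapsto f'_2\mapsto f'_1\mapsto f_1,\qquad
e_3\mapsto e_2\mapsto e_1\mapsto f_1\mapsto f_2\mapsto f_3 .
\]
In both cases $\{e_1,e_3\}$ is sent to $\{f_1,f_3\}$. Conclude by \eqref{eq:block}.
\end{proof}

Let $\Theta\le H$ be the group generated by all the $\Theta_k$. Its elements are closed at every regular level.

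\begin{prop}\label{parallel}
There is a constant $\kappa$ with the following property. Let $n\geq1$ be regular or equal to some $j_k$, let $x\in\{b,c,d\}$ and let $\theta\in\Theta$. Then some $h\in H$ induces $x\theta$ at level $n$ and satisfies
\begin{equation}\label{eq:par}
\|h\|+1\le2^n\big(\kappa\,p_n(x)+\|\theta\|\big).
\end{equation}
\end{prop}

\begin{proof}
We prove \eqref{eq:par} by induction, with numbers $\kappa_n$ in place of $\kappa$. For $n=1$ take $h=x\theta$ and $\kappa_1=1$.

Suppose that $n$ is regular, and put $\kappa_{n+1}=\kappa_n$. If $x\ne\omega_n$, then Lemma \ref{double}(i) at most doubles the left side of \eqref{eq:par}, as required. If $x=\omega_n$, let $y,z$ be the other two letters. Apply Lemma \ref{double}(ii) with $\xi=x\theta$ and $\eta=y\theta$, so that $\eta\xi=z$. The resulting element has length, plus one, at most
\[
2^n\big(\kappa_ns_n+2\|\theta\|\big)=2^{n+1}\big(\kappa_np_{n+1}(x)+\|\theta\|\big).
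\]

Suppose now that $n=j_k$. We pass directly to level $n+2$. The restriction of $x\theta$ to $Q_k$ lies in $\Theta_k$. So there is $\tau\in\Theta_k$ such that $x\theta\tau$ agrees with $y_k$ on $Q_k$, and is therefore open at levels $n$ and $n+1$. Take an element inducing $x\theta\tau$ at level $n$, and apply Lemma \ref{double}(i) twice. Since $\tau$ fixes $\partial_{n+2}$ pointwise, the result $h$ induces $x\theta$ at level $n+2$. It satisfies
\[
\|h\|+1\le2^{n+2}\big(\kappa_np_n(x)+\|\theta\|+\|\tau\|\big).
\]
We have $p_{n+2}=p_n$. By Lemmas \ref{weights}(ii) and \ref{cheap} we may take
\[
\kappa_{j_k+2}=\kappa_{j_k}+C\,4^{j_{k-1}}\,2^{-\delta j_k}.
\]
These increments are summable because $j_k/j_{k-1}\to\infty$. So the $\kappa_n$ are bounded.
\end{proof}

\subsection{Quasi-cubic sets}

For every $n\ge1$ there is $h_n\in H$, with $\|h_n\|\le CL_n$, that induces at level $n$ a letter open at level $n$. If $n$ is not of the form $j_k+1$, this is Proposition \ref{parallel} with $\theta=1$. If $n=j_k+1$, apply Lemma \ref{double}(i) to an element inducing $y_k$ at level $j_k$.

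Put $g_n=ah_n$. For $e\in\partial_{n+1}$ we have $[e]_ng_n=[e_3]_n$. So \eqref{eq:block} reads
\[
[e]_{n+1}=[e]_n\sqcup[e]_ng_n .
\]
Following \cite{EZ}, we form for $m\le n$ the \emph{quasi-cubic set}
\[
F_{m,n}=\{g_m^{\varepsilon_m}\cdots g_{n-1}^{\varepsilon_{n-1}}:\ \varepsilon_i\in\{0,1\}\}.
\]
Induction on $n$ shows that $F_{m,n}$ has $2^{n-m}$ elements, and that
\begin{equation}\label{eq:cube}
[e]_n=\bigsqcup_{g\in F_{m,n}}[e]_m\,g\qquad\text{for all }e\in\partial_n .
\end{equation}
This is the form of the cube independence property that we need. We order these sets recursively, listing $F_{m,n+1}$ as $F_{m,n}$ followed by $F_{m,n}g_n$.

\begin{lem}\label{tour}
Let $\tilde g$ stand for $g^{(12)}$ throughout, or for $\bar g$ throughout. If $z_g\in\Gamma$ and $|z_g|\le t$ for all $g\in F_{m,n}$, then
\[
\Big|\prod_{g\in F_{m,n}}\tilde g^{-1}z_g\,\tilde g\Big|\le2^{n-m}t+CL_n .
\]
\end{lem}

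\begin{proof}
A product of this kind over $F_{m,n+1}$ has the form $X\tilde g_n^{-1}X'\tilde g_n$, where $X$ and $X'$ are products of the same kind over $F_{m,n}$. So the length in the statement is at most
\[
2^{n-m}t+C\sum_{i<n}2^{n-i}L_i=2^{n-m}t+C2^n\sum_{i<n}s_i .
\]
The last sum is at most $Cs_n$ by Lemma \ref{weights}(ii).
\end{proof}

\section{Volume lower estimates}\label{sec:lower}

We first spread a short operation over a block. The exponent $\delta$ is that of Lemma \ref{weights}.

\begin{prop}\label{spread}
Let $n\ge2$, and let $A\subset\partial_n$ be non-empty with $\ell(A)<\infty$. Put $t=CL_n+2^n\ell(A)$, for a suitable constant $C$. Then $\ell([A]_n)\le t$. Moreover, there is a set $\mathcal L\subset\Gamma$ of at least $2^{\delta n2^{n-1}}$ elements of length at most $t$ such that:
\begin{enumerate}
\item[(i)] every element of $\mathcal L$ preserves each set $[e]_n\times\{1,3,5\}$, $e\in A$, and fixes all other points;
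\item[(ii)] distinct elements of $\mathcal L$ have distinct restrictions to each of these sets.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:cube}, $\sigma_{[A]_n}$ is the product of the elements $\bar g^{-1}\sigma_A\bar g$ over $g\in F_{1,n}$. So the first claim follows from Lemma \ref{tour}.

Let $q=\lceil2^{\delta n}\rceil$. Then $q\le2^{n-1}$ and $q\le Cs_n$. For $0\le i<q$ let $z_i$ be the conjugate of $(1\,3\,5)_A$ by $u_{2i}^{(34)}$. Its length is at most $\ell(A)+Cs_n$. For a function $f:F_{1,n}\to\{0,\dots,q-1\}$ set
\[
\Pi_f=\prod_{g\in F_{1,n}}(g^{(12)})^{-1}\,z_{f(g)}\,g^{(12)} .
\]
Lemma \ref{tour} gives $|\Pi_f|\le t$. The factor indexed by $g$ is the product, over $e\in A$, of the $3$-cycles
\[
(eg,1)\mapsto(eu_{2f(g)},3)\mapsto(e,5)\mapsto(eg,1).
\]
The three vertices involved lie in $[e]_n$, so (i) holds.

Fix $e\in A$. By \eqref{eq:cube} the vertices $eg$, $g\in F_{1,n}$, are distinct. If $g$ is the last element of $F_{1,n}$, then all earlier factors fix $(eg,1)$. So $\Pi_f$ sends this point to $(eu_{2f(g)},3)$, which determines $f(g)$. We can now cancel the last factor and repeat the argument. Thus the restriction of $\Pi_f$ to $[e]_n\times\{1,3,5\}$ determines $f$. Take $\mathcal L$ to be the set of all $\Pi_f$.
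\end{proof}

Taking $A=P_{k+1}$ gives the desired lower estimate once $n$ is much larger than $j_k$. For $n$ close to $j_k$ our bound on $\ell(P_{k+1})$ is too large. In that range we spread first and confine afterwards.

\begin{prop}\label{confine}
Let $k\ge1$ and $j=j_k$. There are at least $2^{\delta j2^{j-1}}$ elements of $\Gamma$ that have length at most $CL_j$ and are supported over $[P_{k+1}]_j$.
\end{prop}

\begin{proof}
By Lemmas \ref{cheap} and \ref{weights}(ii) we have $\ell(P_k)\le Cs_j$. So Proposition \ref{spread} applies to $A=P_k$ at level $j$, with $t\le CL_j$. Since $a$ induces $\iota_j$, formula \eqref{eq:P} shows that
\[
Y:=[P_k]_j\setminus[P_k]_j\,a=[P_{k+1}\iota_j]_j .
\]
This is a non-empty union of blocks $[e]_j$ with $e\in P_k$. By \eqref{eq:cost}, $\ell(Y)\le CL_j$.

Let $\sigma=(1\,2\,3\,4)(5\,6)$, an even permutation that sends the odd lanes to the even lanes. For $\Pi\in\mathcal L$ consider the commutator $[\Pi,\sigma_Y]$, of length at most $CL_j$. It is trivial over the complement of $Y$. Over $Y$, in the odd lanes, it agrees with $\Pi^{-1}$. So these commutators are pairwise distinct. Their conjugates by $\bar a$ are supported over $Ya=[P_{k+1}]_j$.
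\end{proof}

\begin{cor}\label{lower}
For all large $n$ we have $\log v_\Gamma(CL_n)\ge c_0\,n2^n$.
\end{cor}

\begin{proof}
Choose $k$ with $j_k<n\le j_{k+1}$ and write $j=j_k$. Then $P_{k+1}\subset\partial_n$.

If $j\le\delta n/2$, then $\ell(P_{k+1})\le C4^j\le Cs_n$. The claim follows from Proposition \ref{spread} with $A=P_{k+1}$.

Suppose that $j>\delta n/2$. For each $g\in F_{j,n}$ choose one of the elements given by Proposition \ref{confine}, and call it $z_g$. The conjugates $\bar g^{-1}z_g\bar g$ are supported over the sets $[P_{k+1}]_j\,g$, which are pairwise disjoint by \eqref{eq:cube}. So different choices give different products. There are at least $2^{\delta j2^{n-1}}$ choices. By Lemma \ref{tour}, each product has length at most $C2^{n-j}L_j+CL_n\le CL_n$.
\end{proof}

\section{Volume upper estimates}\label{sec:upper}

\subsection{A contraction inequality}

Fix a word $w$ in $S$ and consider its trajectories in the closed tile $I_n$. The times at which a trajectory is over an end of $I_n$ fall into maximal groups spent at the same end, with no passage over the other end in between. We call these groups \emph{visits}. Successive visits alternate between the two ends.

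A trajectory \emph{receives} $x\in\{b,c,d\}$ when the letter $x^{(12)}$ is applied while it is over an end, in lane $1$ or $2$. The \emph{label} of a visit is the product in $B$ of the letters received during it. Define
\[
E_n(w)=\sum p_n(\text{label}),
\]
where the sum runs over all visits to the end $0$ of all $6\cdot2^n$ trajectories.

\begin{lem}\label{runs}
Let $n$ be regular and let $x_1,\dots,x_r\in B$. Join $i-1$ to $i+1$ whenever $1<i<r$ and $x_i\in\{1,\omega_n\}$. Call the resulting connected components of $\{1,\dots,r\}$ \emph{runs}. Then
\[
\sum_{\text{runs }U}p_{n+1}\Big(\prod_{i\in U}x_i\Big)\le\sum_{i=1}^rp_n(x_i)+s_n .
\]
\end{lem}

\begin{proof}
We may assume that $\omega_n=d$. Put $\Delta=\frac12(p_n(b)+p_n(c)-p_n(d))$, so that $0\le\Delta\le s_n/2$. Define
\[
f(1)=0,\quad f(b)=p_n(b)-\Delta,\quad f(c)=p_n(c)-\Delta,\quad f(d)=p_n(d).
\]
These values are non-negative and $f(d)=f(b)+f(c)$. So $f$ is subadditive. Also $p_{n+1}\le f+\Delta$.

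Let $r'$ be the number of indices with $x_i\in\{b,c\}$. The left side of the inequality is at most
\[
\sum_if(x_i)+\Delta\cdot\#\{\text{runs}\}=\sum_ip_n(x_i)+\Delta\big(\#\{\text{runs}\}-r'\big).
\]
The joins form a forest and there are at least $r-r'-2$ of them. So there are at most $r'+2$ runs.
\end{proof}

\begin{prop}\label{energy}
For every regular $n$ there is a number $C_n$ such that $E_n(w)\le2|w|+C_n$ for all words $w$.
\end{prop}

\begin{proof}
Each letter of $w$ is received over $0$ by at most two trajectories. Hence $E_1(w)\le2|w|$.

Let $n$ be regular. Under folding, a trajectory in $I_n$ has two lifts to $I_{n+1}$, which are mirror images of each other. Let $x_1,\dots,x_r$ be the labels of its visits. A lift passes to the other half of $I_{n+1}$ exactly when the trajectory receives a letter other than $\omega_n$ at the right end of $I_n$. So a lift is in the same half before and after a visit to that end if and only if the label of the visit lies in $\{1,\omega_n\}$.

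It follows that the visits of a lift correspond to those runs, in the sense of Lemma \ref{runs}, that consist of visits to $0$. The label is the product over the run. Of the two lifts, exactly one makes this visit at the end $0$ of $I_{n+1}$.

The reflection $\iota_n$ permutes the trajectories in $I_n$, exchanges the two ends and preserves labels. Summing over all trajectories in $I_n$, we therefore have
\[
2E_n(w)=\sum\ \sum_ip_n(x_i),\qquad 2E_{n+1}(w)=\sum\ \sum_{\text{runs }U}p_{n+1}\Big(\prod_{i\in U}x_i\Big).
\]
Lemma \ref{runs} gives $E_{n+1}(w)\le E_n(w)+3L_n$.

Now let $n=j_k$, and compare the closed tiles $I_n$ and $I_{n+2}$. In both, the receptions of letters over $0$ are indexed by the same pairs (position in $w$, lane). Suppose that two receptions belong to the same visit in $I_n$. The trajectory between them avoids the right end of $I_n$, so it is also a trajectory in $I_{n+2}$. Hence the two receptions belong to the same visit in $I_{n+2}$. Since $p_{n+2}=p_n$ is subadditive, $E_{n+2}(w)\le E_n(w)$.

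The statement follows by induction.
\end{proof}

\subsection{Crossings}

Return to the action on $\Omega$. A \emph{crossing} of a tile $T$ by $w$ is a piece of a trajectory that starts over one end of $T$, finishes over the other end, and is over the interior of $T$ in between. It is specified by its starting time and its starting point. Crossings play the role of the traverses of \cite{BNZ}. Let $t(T,w)$ be their number.

We note three properties. First, $t(T,w)$ depends only on $w$ and on the marked tile $T$ up to translation. Second, $t(T,ww')\ge t(T,w)+t(T,w')$. Third, if $T'\subset T$ then $t(T,w)\le t(T',w)$. Indeed every crossing of $T$ contains a crossing of $T'$, and distinct crossings of $T$ have no step in common.

\begin{prop}\label{cross}
For every $n\ge8$, every $n$-tile $T$ and every word $w$, we have $t(T,w)\le C|w|/s_n$.
\end{prop}

\begin{proof}
By Fact \ref{tiles}, $T$ contains a marked copy of $I_{m+1}$, where $m$ is regular and $n-7\le m\le n-3$. So it is enough to bound $t(I_{m+1},w)$.

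A crossing of $I_{m+1}$ folds to a piece of trajectory in the closed tile $I_m$. This piece contains exactly one visit to the right end, and the label of that visit is not in $\{1,\omega_m\}$. Each visit arises from at most two crossings. By symmetry, the visits to the right end have total weight $E_m(w)$. Thus Lemma \ref{weights}(ii) and Proposition \ref{energy} give
\[
t(I_{m+1},w)\le\frac{2E_m(w)}{c_0s_m}\le\frac{4|w|+2C_m}{c_0s_m}.
\]
Apply this to $w^r$, divide by $r$ and let $r\to\infty$. By superadditivity, $t(I_{m+1},w)\le4|w|/(c_0s_m)$. Finally $s_m\asymp s_n$.
\end{proof}

\begin{cor}\label{torsion}
The group $\Gamma$ is torsion.
\end{cor}

\begin{proof}
Let $w$ represent $g$. Suppose that an orbit of $\langle g\rangle$ has points on both sides of an $n$-tile $T$. Then some power $w^{r_0}$ has a crossing of $T$. Shifting it in time by multiples of $|w|$ gives $t(T,w^r)\ge r-r_0$ for all $r$. For large $n$ this contradicts Proposition \ref{cross}. So, for some $n$, every orbit of $\langle g\rangle$ lies over at most two $n$-tiles. The orbits have bounded size, and $g$ has finite order.
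\end{proof}

\subsection{Counting elements}

The following count is a variant of the portrait argument of \cite{BNZ}.

\begin{prop}\label{upper}
For all $m\ge8$ we have $\log v_\Gamma(L_m)\le Cm2^m$.
\end{prop}

\begin{proof}
For $z\in\Omega$, let $U_n(z)$ be the union of the $n$-tile under $z$ and the one or two $n$-tiles adjacent to it. The \emph{$n$-type} of $z$ consists of the following data, up to translation: the interval $U_n(z)$ with its marks, the letters $\omega_i$ at the edges joining its tiles, and the position and lane of $z$. By Fact \ref{tiles}(ii), the first two items take a bounded number of values. So there are at most $C2^n$ such types. The $n$-type determines the $(n-1)$-type, and a given $(n-1)$-type comes from at most $C$ different $n$-types.

Let $g$ be represented by a word $w$ with $|w|\le L_m$. Call $z$ \emph{$n$-long} if its trajectory crosses an $n$-tile adjacent to its own. This depends only on the $n$-type of $z$. If $z$ is not $n$-long, its trajectory stays over $U_n(z)$. In that case the displacement and the final lane of $z$ are determined by its $n$-type. For $n$ large, no point is $n$-long.

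Distinct $n$-long points over the same tile give distinct crossings of the adjacent tiles. So by Proposition \ref{cross} the number of $n$-long types is at most $CL_m/s_n$.

Let $\mathcal D_m$ be the set of triples ($m$-type, displacement, final lane) of the points that are not $m$-long. For $n>m$, let $\mathcal D_n$ be the set of triples ($n$-type, displacement, final lane) of the points that are $(n-1)$-long but not $n$-long. The sets $\mathcal D_n$, $n\geq m$, determine the image of every point, and hence determine $g$. We have
\[
\#\mathcal D_m\le C2^m,\qquad \#\mathcal D_n\le CL_m/s_n\le C2^m2^{-\delta(n-m)}\quad(n>m).
\]
Each $\mathcal D_n$ lies in a fixed set of at most $C4^n$ triples. A set of size $X$ has at most $(X+1)^t$ subsets of size at most $t$, for any real $t\ge0$. Therefore
\[
\log v_\Gamma(L_m)\le C\sum_{n\ge m}n\,2^m2^{-\delta(n-m)}\le Cm2^m .\qedhere
\]
\end{proof}

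\begin{proof}[Proof of Theorem \ref{main}]
The group is simple by Proposition \ref{simple} and torsion by Corollary \ref{torsion}. The upper estimate is Proposition \ref{upper}. Since $L_{n+1}\ge2L_n$, there is a fixed $n_0$ such that $CL_{n-n_0}\le L_n$, where $C$ is the constant of Corollary \ref{lower}. That corollary then gives the lower estimate.
\end{proof}

\section{Applications to prescribed growth}\label{sec:appl}

By Theorem \ref{main} and the monotonicity of $v_\Gamma$,
\begin{equation}\label{eq:all}
\log v_\Gamma(R)\asymp n2^n\qquad\text{for }L_n\le R\le L_{n+1}.
\end{equation}
Recall also that $2\le L_{n+1}/L_n\le3$. It remains to choose the parameters. As in \cite{BE2}, we alternate between a string with strong contraction and a string with almost none.

\begin{proof}[Proof of Theorems \ref{B} and \ref{A}]
Let $D\ge6$ be a multiple of $3$, to be fixed below. Put $j_k=(k+1)!\,D-1$ for $k\ge1$. We build $\omega$ by concatenating the strings
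\[
(dcb)^{D/3}\qquad\text{and}\qquad dc\,b^{D-2},
\]
both of length $D$. Any such choice satisfies the conditions of Notation \ref{param}. Neutral levels can occur only in the last two positions of a string.

Consider a string that starts at level $n$. If it is of the first kind, Lemma \ref{weights}(iii) gives $L_{n+D}\ge c_1\lambda_0^DL_n$ with an absolute constant $c_1>0$. If it is of the second kind, the weights of $c$ and $d$ do not change after its first two letters. The triangle inequality then gives $s_{n+D}\le2s_{n+2}\le5s_n$, so $L_{n+D}\le5\cdot2^DL_n$.

Put $\rho_n=\phi(L_n)/(n2^n)$. By \eqref{eq:reg}, in the two cases we have respectively
\[
\frac{\rho_{n+D}}{\rho_n}\ge\frac{c_1^\beta}{K(D+1)}\Big(\frac{\lambda_0^\beta}{2}\Big)^D
\qquad\text{and}\qquad
\frac{\rho_{n+D}}{\rho_n}\le5K\,2^{-(1-\gamma)D}.
\]
We have $\lambda_0^\beta>2$ and $\gamma<1$. Fix $D$ so large that the first bound is at least $1$ and the second is at most $1$.

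Now choose the strings one at a time. When the letters below level $n$ have been chosen, $\rho_n$ is known. Append a string of the first kind if $\rho_n<1$, and of the second kind otherwise. Along one string, $\rho$ changes by a bounded factor. It does not decrease over a string that starts with $\rho_n<1$, and does not increase over a string that starts with $\rho_n\ge1$. Hence $\rho_n\asymp1$, that is, $\phi(L_n)\asymp n2^n$.

With \eqref{eq:reg} and \eqref{eq:all}, this gives $\log v_\Gamma(R)\asymp\phi(R)$. The left inequality in \eqref{eq:reg} allows us to absorb multiplicative constants into the argument of $\phi$, so $v_\Gamma\simeq\exp\phi$. Theorem \ref{A} is the case $\phi(R)=R^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $\omega=(dcb)^\infty$ and any sequence $(j_k)$ as in Notation \ref{param}. Then $\Gamma$ contains the first Grigorchuk group. Let $k(n)$ be the number of indices $k\geq0$ with $j_k\le n$. Since $j_{k+1}/j_k\to\infty$, we have $k(n)=o(\log n)$. Applying Lemma \ref{weights}(iii) to each maximal interval of regular levels below $n$, we get
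\[
L_n=\lambda_0^n\,e^{O(k(n))}=\lambda_0^n\,n^{o(1)}.
\]
For $L_n\le R\le L_{n+1}$ it follows that $n\asymp\log R$ and $2^n=R^{\alpha_0}(\log R)^{o(1)}$. The statement now follows from \eqref{eq:all}.
\end{proof}

\section{Final remarks and questions}\label{sec:final}

\subsection{The ends of the range}

Theorem \ref{B} does not reach the two ends of the range covered by \cite{BE2} for general groups. At the lower end, the obstacle is the factor $n$ in Theorem \ref{main}, which comes from large alternating subgroups. At the upper end, both estimates use that $L_n/2^n$ grows exponentially, and this fails for growth close to exponential.

\begin{ques}
Is there a finitely generated simple group of growth $\exp(R/\log R)$? Can the logarithmic factor in Theorem \ref{C} be removed?
\end{ques}

\subsection{Substitutional examples}

The sparseness of the neutral levels is what makes the error terms in Proposition \ref{parallel} summable. The simple groups defined by stationary substitutions in \cite{Nek18,Nek25} have defects at every scale, and our argument does not determine their growth.

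\begin{ques}
What are the volume exponents of these groups? Do they agree with the upper bounds of \cite{BNZ}?
\end{ques}

\end{document}
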